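\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{\textsc{Theorem}}
\newcounter{exe}
\newtheorem{cor}[exe]{\textsc{Corollary}}
\newtheorem{lemma}[exe]{\textsc{Lemma}}
\newtheorem{prop}[exe]{\textsc{Proposition}}
\newcommand{\ord}{\mathop{\mathrm{ord}}\nolimits}

\title{On Artin's Conjecture for Forms of Degree Five and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Artin conjectured that a form of degree $d$ in more than $d^2$ variables has a non-trivial zero over every field $\mathbb{Q}_p$. This paper shows that the conjecture is false for quintic forms, by exhibiting an explicit quintic form in $27$ variables with no non-trivial $2$-adic zero. More generally, for every $d \ge 4$ there is such a form of degree $d$ in $d^2 + \lfloor d/2 \rfloor$ variables. It follows that Artin's conjecture holds in degree $d$ if and only if $d \le 3$.
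\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A homogeneous equation can only have a non-trivial integer solution if it has one in every $p$-adic field. E. Artin conjectured that this local condition is automatic for a form of degree $d$ in $s > d^2$ variables. The conjecture is true for $d = 2$ by the work of Hasse \cite{hasse}, and for $d = 3$ by the work of Demyanov and Lewis (cf. \cite{lewis}). Ax and Kochen \cite{axkochen} proved it in each degree for all but finitely many primes. It is also true for diagonal forms \cite{davenportlewis}, and its analogue for pairs of diagonal forms has been studied at length (cf. \cite{bruderngodinho, vargas}).

In 1966 Terjanian \cite{terjanian} found a quartic form in $18$ variables with no non-trivial zero over $\mathbb{Q}_2$. Many other counterexamples followed (cf. \cite{arkhipov, chakri}), but for sixty years all of them had even degree. Very recently Li found three cubic forms in $28$ variables with no common non-trivial $2$-adic zero (\cite{li}, as reported in \cite{dietmannwooley}). Substituting three copies of this system into a cubic form in nine variables without non-trivial zeros gives a counterexample of degree nine. Such compositions cannot produce a form of prime degree.

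This paper is mainly concerned with the first undecided degree, $d = 5$. Birch and Lewis \cite{birchlewis} proved the conjecture for quintic forms when $p$ is large. The admissible range was brought down to $p \ge 47$ by Leep and Yeomans \cite{leepyeomans}, to $p \ge 17$ by Heath-Brown \cite{heathbrown}, and to $p \ge 11$ by Dumke \cite{dumke}. There are results of the same kind for $d = 7$ and $d = 11$ (cf. \cite{wooley711, beneishkeyes}). Heath-Brown asked whether the quintic case holds for every prime (cf. Question 2 in \cite{survey}). We show that it does not, and the same construction works in all higher degrees.

A vector over $\mathbb{Z}_2$ is called primitive if at least one of its entries is odd. Our main theorem is the following.

\begin{thm}\label{main} Let $d \ge 4$. Then:
\begin{enumerate}
\item[(i)] There is an integral form $F$ of degree $d$ in $2d+1$ variables for which the congruence
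\begin{equation}\label{congruence}
F \equiv 0 \pmod 4
\end{equation}
has no primitive solution.
\item[(ii)] There is a non-singular integral form of degree $d$ in $d^2 + \lfloor d/2 \rfloor$ variables with no non-trivial zero over $\mathbb{Q}_2$.
\end{enumerate}
In particular, there is a quintic form in $27$ variables with no non-trivial zero over $\mathbb{Q}_2$.
\end{thm}

The case $d = 4$ is Terjanian's, and no novelty is claimed for even $d$. To our knowledge no counterexample of prime degree has been published before. The proof is elementary and needs no computer calculation. The quintic form is written out in Section \ref{quintic}.

Artin also conjectured that ten variables suffice for a cubic form over $\mathbb{Q}$, and this was recently proved by Bonolis, Browning, Glas and Wang \cite{bbgw}. Together with the positive results above, Theorem \ref{main} determines all degrees in which the bound $d^2$ is valid, both locally and globally.

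\begin{thm}\label{classification} Let $d \ge 1$.
\begin{enumerate}
\item[(i)] Every form of degree $d$ in more than $d^2$ variables over $\mathbb{Q}_p$ has a non-trivial zero, for all primes $p$, if and only if $d \le 3$.
\item[(ii)] Assume that $d$ is odd. Every form of degree $d$ in more than $d^2$ variables over $\mathbb{Q}$ has a non-trivial rational zero if and only if $d \le 3$.
\end{enumerate}
\end{thm}

\begin{proof} Both statements are trivial for $d = 1$. The first holds for $d = 2, 3$ by \cite{hasse, lewis}, and the second holds for $d = 3$ by Theorem 1.1 in \cite{bbgw}. For $d \ge 4$ the form in Theorem \ref{main}(ii) contradicts both.
\end{proof}

There is also a consequence for diagonal equations, through a reduction of Br\"{u}dern and Robert (cf. Section 2 in \cite{brudernrobert}). For systems, Artin's bound is the sum of the squares of the degrees. Wooley \cite{wooleydiagonal} showed that it can fail for diagonal forms of differing degrees, and left open the case in which all degrees are odd.

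\begin{cor}\label{diagonal} For some $r$ there is a system of one diagonal quintic form and $r$ linear forms, in $27 + r$ variables, with no non-trivial zero over $\mathbb{Q}_2$.
\end{cor}

\begin{proof} Let $G$ be the quintic form in Theorem \ref{main}(ii). Write $G = c_1L_1^5 + \cdots + c_mL_m^5$ with rational numbers $c_i$ and rational linear forms $L_i$. Since $G$ has no non-trivial zero, the map $(L_1, \cdots, L_m)$ is injective. Its image is therefore defined by $r = m - 27$ linear equations, and $c_1X_1^5 + \cdots + c_mX_m^5$ has no non-trivial zero on this image.
\end{proof}

We remark that the method is specific to $p = 2$. For quintic forms over $\mathbb{Q}_p$, the primes $p = 3, 5, 7$ remain undecided.

\section{Notation}\label{notation}

For $u \in \mathbb{Z}_2$ let $\bar{u} \in \{0, 1\}$ be the parity of $u$. It will always be regarded as an ordinary integer, and not as an element of $\mathbb{F}_2$. Let $[d] = \{1, \cdots, d\}$. Given $\mathbf{x} = (x_1, \cdots, x_d)$ and a non-empty set $S \subset [d]$, write
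\[ x_S = \prod_{i \in S} x_i \quad \text{and} \quad \bar{x}_S = \prod_{i \in S} \bar{x}_i. \]
Define $\nu(\mathbf{x}) = 1$ if $\mathbf{x}$ is primitive and $\nu(\mathbf{x}) = 0$ otherwise. Then
\begin{equation}\label{nu}
\nu(\mathbf{x}) = 1 - \prod_{i=1}^d (1 - \bar{x}_i) = \sum_{\emptyset \ne S \subset [d]} (-1)^{|S|-1} \bar{x}_S.
\end{equation}
In particular, the form of degree $d$ given by
\[ N(\mathbf{x}) = \sum_{\emptyset \ne S \subset [d]} x_S \, x_{\min S}^{d - |S|} \]
satisfies $N(\mathbf{x}) \equiv \nu(\mathbf{x}) \pmod 2$.

\section{Some Classical Results}\label{classical}

The two results in this section go back to Terjanian's example. The first reduces Theorem \ref{main} to its first part.

\begin{lemma}\label{stack} Let $d \ge 2$, and let $F$ be an integral form of degree $d$ in $2d+1$ variables for which \eqref{congruence} has no primitive solution. Then there is a non-singular integral form of degree $d$ in $d^2 + \lfloor d/2 \rfloor$ variables with no non-trivial zero over $\mathbb{Q}_2$.
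\end{lemma}

\begin{proof} Let $m = \lfloor d/2 \rfloor$, and let $\mathbf{v}_0, \cdots, \mathbf{v}_{m-1}, \mathbf{w}$ be disjoint sets of variables. Define
\[ G = F(\mathbf{v}_0) + 4F(\mathbf{v}_1) + \cdots + 4^{m-1}F(\mathbf{v}_{m-1}) + 2^{d-1}N(\mathbf{w}), \]
where the last term is omitted if $d$ is even. In both cases $G$ has $d^2 + m$ variables.

Every non-zero vector is a power of $2$ times a primitive vector. Hence $\mathbf{v}_t \ne \mathbf{0}$ implies that $\ord_2 (4^tF(\mathbf{v}_t))$ is finite and congruent to $2t$ or $2t+1$ mod $d$. Likewise $\mathbf{w} \ne \mathbf{0}$ implies $\ord_2(2^{d-1}N(\mathbf{w})) \equiv d-1 \pmod d$. The non-zero terms of $G$ therefore have distinct orders. At a primitive vector one of these orders is at most $d-1$, and so $G$ has no primitive zero mod $2^d$.

The same is true of every integral form congruent to $G$ mod $2^d$. The discriminant is a non-zero polynomial in the coefficients, so it cannot vanish at all of these forms. Any one at which it does not vanish proves the lemma.
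\end{proof}

\begin{lemma}[Terjanian]\label{quartic} Let
\[ Q(a, b, c) = a^4 + b^4 + c^4 - a^2b^2 - a^2c^2 - b^2c^2 - abc(a+b+c). \]
Then $F = Q(\mathbf{u}_1) + Q(\mathbf{u}_2) + Q(\mathbf{u}_3)$ is a quartic form in nine variables with no primitive zero mod $4$.
\end{lemma}

\begin{proof} If at least one of $a, b, c$ is even, then $4$ divides $abc(a+b+c)$. If all three are odd, then $abc(a+b+c) \equiv ab + ac + bc \equiv 3 \pmod 4$. Considering one, two or three odd entries in turn, we find that $Q \equiv 1 \pmod 4$ at every primitive triple. At the other triples $Q \equiv 0 \pmod 4$. Hence $F \equiv 1, 2$ or $3 \pmod 4$ at every primitive vector.
\end{proof}

This settles $d = 4$, and from now on we assume that $d \ge 5$.

\section{Detecting Parities Mod 4}\label{parities}

Terjanian's argument depends on a form whose value mod $4$ is determined by the parities of its variables. A form of odd degree with this property can only take even values, since it changes sign with its argument. We get around this with an additional variable $z$. When $z$ is odd it can be scaled to $1$, and the remaining variables are then free of the constraint of homogeneity. The price is that the same form must also be controlled when $z$ is even.

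An integer $k \ge 1$ will be called admissible if $k \le d-2$, or if $k = d-1$ and $d$ is odd. For admissible $k$ define the form of degree $d$
\[ \Phi(z; u_1, \cdots, u_k) = z^{d-1-k} \, u_1 \cdots u_k \, \big(u_1 + \cdots + u_k - (k-1)z\big). \]

\begin{lemma}\label{phi} Let $k$ be admissible and let $z, u_1, \cdots, u_k \in \mathbb{Z}_2$.
\begin{enumerate}
\item[(i)] If $z = 1$, then $\Phi \equiv \bar{u}_1 \cdots \bar{u}_k \pmod 4$.
\item[(ii)] If $z$ is even, then $\Phi$ is even.
\end{enumerate}
\end{lemma}

\begin{proof} Let $z = 1$. If two or more of the $u_i$ are even, then $4$ divides their product. If exactly one is even, then the product and the last factor of $\Phi$ are both even. If all are odd, write $u_i = 1 + 2t_i$ and $t = t_1 + \cdots + t_k$. The product is congruent to $1 + 2t$ mod $4$ and the last factor equals $1 + 2t$, so that $\Phi \equiv (1+2t)^2 \equiv 1 \pmod 4$. This proves (i).

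Now let $z$ be even. If $k \le d-2$, then $z$ divides $\Phi$. Otherwise $k = d-1$ is even, so either some $u_i$ is even or $u_1 + \cdots + u_k$ is even. This proves (ii).
\end{proof}

We also need a form with the opposite behavior. For $1 \le k \le d-2$ define
\[ \Psi(z; u_1, \cdots, u_k) = (u_1^2 - zu_1)(u_k^2 - zu_k) \, u_1^{e} \prod_{1 < i < k} u_i, \]
where $e = d - 2 - \max\{k, 2\} \ge 0$. This form also has degree $d$.

\begin{lemma}\label{psi} Let $1 \le k \le d-2$ and let $z, u_1, \cdots, u_k \in \mathbb{Z}_2$.
\begin{enumerate}
\item[(i)] If $z = 1$, then $\Psi \equiv 0 \pmod 4$.
\item[(ii)] If $z$ is even, then $\Psi \equiv \bar{u}_1 \cdots \bar{u}_k \pmod 2$.
\end{enumerate}
\end{lemma}

\begin{proof} For $z = 1$ the first two factors are even. For even $z$, the form $\Psi$ is congruent mod $2$ to a monomial in which each of $u_1, \cdots, u_k$ appears.
\end{proof}

\section{Outline of The Proof of Theorem \ref{main}}\label{outline}

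The variables of $F$ are $z$, $\mathbf{x} = (x_1, \cdots, x_d)$ and $\mathbf{y} = (y_1, \cdots, y_d)$, and $F$ has the shape
\begin{equation}\label{F}
F = P(z, \mathbf{x}) + T_1 + T_2 + T_3 + 2H(z, \mathbf{y}).
\end{equation}
When $z$ is even, $F$ imitates $N(\mathbf{x}) + 2N(\mathbf{y})$. Its vanishing mod $2$ forces $\mathbf{x}$ to be even, and its vanishing mod $4$ then forces $\mathbf{y}$ to be even. This accounts for $2d$ variables, which is the most that can be done over $\mathbb{F}_2[t]/(t^2)$, by Chevalley's theorem.

The extra variable is gained when $z = 1$. Whenever $F$ is even, the first four terms of \eqref{F} will each be $0$ or $1$ mod $4$, and they will never all be $1$. Their sum is then $0$ or $2$, and in the second case the carry $1 + 1 = 2$ prevents a solution. The term $2H$ excludes the first case without disturbing the second.

The main ingredient is the form $P$, which has to be congruent to $\nu(\mathbf{x})$ mod $2$ for both parities of $z$. Lemmas \ref{phi} and \ref{psi} handle the terms of \eqref{nu} with $|S| \le d-2$ mod $4$, but not the terms of higher degree. The forms $T_j$ are therefore arranged so that $F$ can only be even when a prescribed group of at least two of the $x_i$ is even. The terms of higher degree then vanish mod $4$.

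Section \ref{variables} chooses these groups, Section \ref{level-zero} constructs $P$ and the $T_j$, and Section \ref{level-one} constructs $H$. The congruence \eqref{congruence} is studied in Section \ref{final}.

\section{Grouping of Variables}\label{variables}

For $d = 5$ let
\begin{align*}
A_1 &= \{1, 2\}, & A_2 &= \{3, 4\}, & A_3 &= \{1, 2, 5\},\\
B_1 &= \{1, 2\}, & B_2 &= \{3, 4\}, & B_3 &= \{5\}.
\end{align*}
For $d \ge 6$ let
\begin{align*}
A_1 &= \{1, 2\}, & A_2 &= \{3, 4\}, & A_3 &= \{5, \cdots, d\},\\
B_1 &= \{5, \cdots, d\}, & B_2 &= \{3, 4\}, & B_3 &= \{1, 2\}.
\end{align*}
The sets $A_j$ will index the variables $x_i$, and the sets $B_j$ will index the variables $y_i$. Only the following properties will be used.
\begin{enumerate}
\item[(a)] The sets $A_1, A_2, A_3$ cover $[d]$, and the sets $B_1, B_2, B_3$ partition $[d]$ into non-empty parts.
\item[(b)] Each $A_j$ has at least two elements, and those with exactly two elements are pairwise disjoint.
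\item[(c)] Each of the numbers $|A_j| + |B_j|$ is admissible.
\end{enumerate}
Properties (a) and (b) are clear. As for (c), the three numbers are $4, 4, 4$ when $d = 5$, and they are $d-2, 4, d-2$ when $d \ge 6$.

Define the integers
\[ \alpha_j = \prod_{i \in A_j} (1 - \bar{x}_i) \quad \text{and} \quad \beta_j = \prod_{i \in B_j} \bar{y}_i. \]
Thus $\alpha_j = 1$ exactly when $x_i$ is even for all $i \in A_j$. By (a),
\begin{equation}\label{cover}
\alpha_1\alpha_2\alpha_3 = 1 - \nu(\mathbf{x}).
\end{equation}

\section{The Forms at Level Zero}\label{level-zero}

\begin{prop}\label{main-lemma} There is an integral form $P(z, \mathbf{x})$ of degree $d$ with the following properties.
\begin{enumerate}
\item[(i)] If $z = 1$ or $z$ is even, then $P \equiv \nu(\mathbf{x}) \pmod 2$.
\item[(ii)] If $z = 1$ and $\alpha_j = 1$ for some $j$, then $P \equiv \nu(\mathbf{x}) \pmod 4$.
\end{enumerate}
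\end{prop}

\begin{proof} For each non-empty $S \subset [d]$ we construct a form $M_S$ of degree $d$ which satisfies (i) and (ii) with $\bar{x}_S$ in place of $\nu(\mathbf{x})$. By \eqref{nu}, the form
\[ P = \sum_{\emptyset \ne S \subset [d]} (-1)^{|S|-1} M_S \]
will then have the required properties.

Suppose first that $|S| \le d-2$. List the variables $x_i$ with $i \in S$ in increasing order of $i$, and define
\[ M_S = \Phi\big(z; (x_i)_{i \in S}\big) + \Psi\big(z; (x_i)_{i \in S}\big). \]
By Lemmas \ref{phi} and \ref{psi}, we have $M_S \equiv \bar{x}_S \pmod 4$ when $z = 1$, and $M_S \equiv \bar{x}_S \pmod 2$ when $z$ is even.

Suppose next that $|S| \ge d-1$. If $S = [d]$, define $M_S = x_S$. If $S = [d] - \{i\}$, define $M_S = x_S \, x_{i'}$, where $i' \in S$ is chosen as follows. If $i$ lies in a set $A_j$ with two elements, then this set is unique by (b), and $i'$ is its other element. Otherwise $i' = \min S$.

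In both cases $M_S \equiv \bar{x}_S \pmod 2$, which gives (i). Moreover, for every $j$, the monomial $M_S$ has degree at least two in the variables $x_l$ with $l \in A_j$. Indeed, $S$ contains at least two elements of $A_j$ unless $A_j = \{i, i'\}$, and in that case $x_{i'}^2$ divides $M_S$. Hence $\alpha_j = 1$ implies $M_S \equiv 0 \pmod 4$. It also implies $\bar{x}_S = 0$, because $S$ meets $A_j$. This gives (ii).
\end{proof}

By (c) we may define, for $j = 1, 2, 3$, the form of degree $d$
\[ T_j = \Phi\big(z; (z - x_i)_{i \in A_j}, (y_i)_{i \in B_j}\big). \]

\begin{lemma}\label{T} The forms $T_j$ have the following properties.
\begin{enumerate}
\item[(i)] If $z = 1$, then $T_j \equiv \alpha_j\beta_j \pmod 4$.
\item[(ii)] If $z$ is even, then $T_j$ is even.
\item[(iii)] If $z$ and all the $x_i$ are even, then $T_j \equiv 0 \pmod 4$.
\end{enumerate}
\end{lemma}

\begin{proof} The parity of $1 - x_i$ is $1 - \bar{x}_i$, so (i) and (ii) follow from Lemma \ref{phi}. For (iii), notice that $T_j$ is divisible by $\prod_{i \in A_j} (z - x_i)$ and that $|A_j| \ge 2$.
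\end{proof}

\section{The Form at Level One}\label{level-one}

Define
\[ H(z, \mathbf{y}) = \prod_{j=1}^3 \big(z^{|B_j|} + y_{B_j}\big) + \sum_{\emptyset \ne S \subsetneq [d]} y_S \big(y_{\min S}^{d-|S|} + z^{d-|S|}\big). \]
Since the sets $B_j$ partition $[d]$, this is a form of degree $d$.

\begin{lemma}\label{H} The form $H$ has the following properties.
\begin{enumerate}
\item[(i)] If $z = 1$, then $H \equiv (1 - \beta_1)(1 - \beta_2)(1 - \beta_3) \pmod 2$.
\item[(ii)] If $z$ is even, then $H \equiv \nu(\mathbf{y}) \pmod 2$.
\end{enumerate}
\end{lemma}

\begin{proof} Let $z = 1$. If $y_S$ is odd, then so is $y_{\min S}$, and the factor multiplying $y_S$ is even. Hence every term of the sum is even, and (i) follows. Now let $z$ be even. The product is congruent to $\bar{y}_{[d]}$ mod $2$, and the term of the sum indexed by $S$ is congruent to $\bar{y}_S$. Thus (ii) follows from \eqref{nu}.
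\end{proof}

\section{The Congruence Mod 4}\label{final}

Let $F$ be given by \eqref{F}, and let $(z, \mathbf{x}, \mathbf{y}) \in \mathbb{Z}_2^{2d+1}$ be primitive. We show that $F \not\equiv 0 \pmod 4$, treating the two parities of $z$ in separate subsections.

\subsection{} Let $z$ be even.

By Proposition \ref{main-lemma}(i) and Lemma \ref{T}(ii) we have $F \equiv \nu(\mathbf{x}) \pmod 2$. So $F$ is odd unless all the $x_i$ are even. In that case $\mathbf{y}$ is primitive, and $2^d$ divides $P(z, \mathbf{x})$ by homogeneity. Lemmas \ref{T}(iii) and \ref{H}(ii) now give
\[ F \equiv 2\nu(\mathbf{y}) = 2 \pmod 4. \]

\subsection{} Let $z$ be odd.

Dividing the vector by the unit $z$ multiplies $F$ by a unit, so we can assume that $z = 1$. Consider the integer
\[ W = \nu(\mathbf{x}) + \alpha_1\beta_1 + \alpha_2\beta_2 + \alpha_3\beta_3. \]
By \eqref{cover} its four terms cannot all equal $1$, and so $0 \le W \le 3$. Proposition \ref{main-lemma}(i) and Lemma \ref{T}(i) give $F \equiv W \pmod 2$. It remains to treat $W = 0$ and $W = 2$.

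If $\alpha_1 = \alpha_2 = \alpha_3 = 0$, then \eqref{cover} gives $\nu(\mathbf{x}) = 1$ and $W = 1$. Hence some $\alpha_j$ equals $1$, and Proposition \ref{main-lemma}(ii) applies. Together with Lemmas \ref{T}(i) and \ref{H}(i), it shows that
\[ F \equiv W + 2(1 - \beta_1)(1 - \beta_2)(1 - \beta_3) \pmod 4. \]

Suppose that $W = 0$. Then $\nu(\mathbf{x}) = 0$, so every $\alpha_j$ equals $1$ and every $\beta_j$ equals $0$. Therefore $F \equiv 0 + 2 \pmod 4$.

Suppose that $W = 2$. Then $\alpha_j\beta_j = 1$ for some $j$, so the product above vanishes. Therefore $F \equiv 2 + 0 \pmod 4$.

This proves part (i) of Theorem \ref{main} for $d \ge 5$. Lemma \ref{quartic} gives it for $d = 4$, and part (ii) follows from Lemma \ref{stack}. \qed

\section{The Quintic Form}\label{quintic}

We record the construction for $d = 5$. All indices below run over $\{1, \cdots, 5\}$. We have
\begin{align*}
P = {}& \sum_i \Big( z^3x_i^2 + x_i^3(x_i - z)^2 \Big) \\
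& - \sum_{i<j} x_ix_j \Big( z^2(x_i + x_j - z) + x_i(x_i - z)(x_j - z) \Big) \\
& + \sum_{i<j<k} x_ix_jx_k \Big( z(x_i + x_j + x_k - 2z) + (x_i - z)(x_k - z) \Big) \\
& - (x_1^2 + x_2^2)x_3x_4x_5 - x_1x_2(x_3^2 + x_4^2)x_5 - x_1^2x_2x_3x_4 + x_1x_2x_3x_4x_5,\\[4pt]
T_1 = {}& (z - x_1)(z - x_2)\,y_1y_2\,(y_1 + y_2 - x_1 - x_2 - z),\\
T_2 = {}& (z - x_3)(z - x_4)\,y_3y_4\,(y_3 + y_4 - x_3 - x_4 - z),\\
T_3 = {}& (z - x_1)(z - x_2)(z - x_5)\,y_5\,(y_5 - x_1 - x_2 - x_5),\\[4pt]
H = {}& (z^2 + y_1y_2)(z^2 + y_3y_4)(z + y_5) + \sum_{1 \le |S| \le 4} y_S\big(y_{\min S}^{5-|S|} + z^{5-|S|}\big).
\end{align*}
The quintic form $F = P + T_1 + T_2 + T_3 + 2H$ has eleven variables and no primitive zero mod $4$. Consequently
\[ F(\mathbf{v}_0) + 4F(\mathbf{v}_1) + 16N(\mathbf{w}) \]
is a quintic form in $11 + 11 + 5 = 27$ variables whose only zero over $\mathbb{Q}_2$ is the trivial one.

\begin{thebibliography}{99}

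\bibitem{hasse} H. Hasse, \emph{\"{U}ber die Darstellbarkeit von Zahlen durch quadratische Formen im K\"{o}rper der rationalen Zahlen}, J. Reine Angew. Math. 152 (1923), 129--148.

\bibitem{lewis} D. J. Lewis, \emph{Cubic homogeneous polynomials over $p$-adic number fields}, Ann. of Math. (2) 56 (1952), 473--478.

\bibitem{axkochen} J. Ax and S. Kochen, \emph{Diophantine problems over local fields. I}, Amer. J. Math. 87 (1965), 605--630.

\bibitem{davenportlewis} H. Davenport and D. J. Lewis, \emph{Homogeneous additive equations}, Proc. Roy. Soc. Ser. A 274 (1963), 443--460.

\bibitem{bruderngodinho} J. Br\"{u}dern and H. Godinho, \emph{On Artin's conjecture, II: Pairs of additive forms}, Proc. London Math. Soc. (3) 84 (2002), 513--538.

\bibitem{vargas} J. Campos Vargas, \emph{On Artin's conjecture for pairs of diagonal forms}, arXiv:2009.13024.

\bibitem{terjanian} G. Terjanian, \emph{Un contre-exemple \`{a} une conjecture d'Artin}, C. R. Acad. Sci. Paris S\'{e}r. A-B 262 (1966), A612.

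\bibitem{arkhipov} G. I. Arkhipov and A. A. Karatsuba, \emph{Local representation of zero by a form}, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981), 948--961.

\bibitem{chakri} L. Chakri and E. M. Hanine, \emph{Anisotropic forms modulo $p^2$}, Acta Arith. 108 (2003), 147--151.

\bibitem{li} Li, \emph{Three cubic forms in $28$ variables over $\mathbb{Q}_2$ violating the Artin-type bound}, preprint, Hexagon:2612.04441 (2026).

\bibitem{dietmannwooley} R. Dietmann and T. D. Wooley, \emph{Systems of cubic forms: semistability, minimal models and local solubility}, arXiv:2612.43720.

\bibitem{birchlewis} B. J. Birch and D. J. Lewis, \emph{$p$-adic forms}, J. Indian Math. Soc. (N.S.) 23 (1959), 11--32.

\bibitem{leepyeomans} D. B. Leep and C. C. Yeomans, \emph{Quintic forms over $p$-adic fields}, J. Number Theory 57 (1996), 231--241.

\bibitem{heathbrown} D. R. Heath-Brown, \emph{Zeros of $p$-adic forms}, Proc. Lond. Math. Soc. (3) 100 (2010), 560--584.

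\bibitem{dumke} J. H. Dumke, \emph{$p$-adic zeros of quintic forms}, Math. Comp. 86 (2017), 2469--2478.

\bibitem{wooley711} T. D. Wooley, \emph{Artin's conjecture for septic and unidecic forms}, Acta Arith. 133 (2008), 25--35.

\bibitem{beneishkeyes} L. Beneish and C. Keyes, \emph{Effective Bertini theorems and zeros of $p$-adic forms of degrees $7$ and $11$}, arXiv:2508.20192.

\bibitem{survey} D. R. Heath-Brown, \emph{Artin's conjecture on zeros of $p$-adic forms}, arXiv:1002.3754.

\bibitem{bbgw} D. Bonolis, T. Browning, J. Glas and V. Y. Wang, \emph{The Artin--Davenport conjecture on cubic forms}, arXiv:2610.08226.

\bibitem{brudernrobert} J. Br\"{u}dern and O. Robert, \emph{On Artin's conjecture: linear slices of diagonal hypersurfaces}, arXiv:1806.05039.

\bibitem{wooleydiagonal} T. D. Wooley, \emph{Artin's conjecture and systems of diagonal equations}, arXiv:1307.1396.

\end{thebibliography}

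\end{document}
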